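\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{\sc Remark}
\newtheorem{question}[theorem]{\sc Question}

\newcommand{\bC}{{\mathbb C}}
\newcommand{\bQ}{{\mathbb Q}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\bF}{{\mathbb F}}
\newcommand{\Ga}{{\mathbb G}_a}
\newcommand{\Gm}{{\mathbb G}_m}
\newcommand{\Mon}{{\rm Mon}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\lk}{\bar\kappa}
\newcommand{\m}{\setminus}

\title[Monodromy and planes in affine three-space]{On the monodromy of polynomials in three variables and the rectification of planes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Abhyankar--Sathaye conjecture for planes in $\bC^3$ whose complement contains a cylinder, and for planes which are stable under a connected algebraic group. We also describe the polynomials with irreducible fibres and affine-ruled general fibre, and obtain a three-variable version of Dimca's theorem on trivial monodromy.
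\end{abstract}
\maketitle

\section{Introduction}\label{intro}

A polynomial on $\bC^n$ is a \emph{coordinate} if it is a component of a polynomial automorphism. Its zero set is then called \emph{rectifiable}. In two variables there are two well-known criteria for recognising a coordinate. By Abhyankar--Moh \cite{AM} and Suzuki \cite{Su}, it is enough that one fibre be a reduced affine line. By Dimca \cite{Di}, who builds on work of Miyanishi--Sugie \cite{MS} and Kaliman \cite{Ka1}, it is also enough that the monodromy be trivial and all fibres irreducible. Parameswaran and Tib\u ar \cite{PT} studied the second criterion on other surfaces.

We consider both criteria for a polynomial $f:\bC^3\to\bC$. The first one becomes the Abhyankar--Sathaye conjecture: every \emph{plane}, that is, every closed surface $H\subset\bC^3$ isomorphic to $\bC^2$, should be rectifiable. Counterexamples have recently been given in all ambient dimensions $\ge4$ \cite{OA}, so dimension three is the remaining case. The conjecture is known for equations which are linear in one variable \cite{Sa}, in degree at most four \cite{Ku}, and under assumptions on the surface at infinity \cite{Ki}. The main general result is Kaliman's theorem \cite{Ka2}:
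\begin{equation}\label{eq:kaliman}
\text{\emph{if the general fibre of $f$ is isomorphic to $\bC^2$, then $f$ is a coordinate.}}
\end{equation}
The difficulty is therefore to pass from a single fibre to the general one.

Our main result achieves this from a hypothesis which involves neither the degree nor the shape of the equation:
\begin{quote}
\emph{A smooth $\bZ$-acyclic surface in $\bC^3$ is rectifiable if and only if its complement contains a cylinder.}
\end{quote}
A \emph{cylinder} is a nonempty Zariski open set of the form $Z\times\bC$. The full conjecture is not proved here; Theorem \ref{t:alternative} describes the cases which remain.

We write $A=\bC[x,y,z]$ and $F_t=f^{-1}(t)$. The letter $F$ denotes a general fibre, and $\Mon^if\subset GL(H^i(F,\bQ))$ is the monodromy group. The logarithmic Kodaira dimension is denoted by $\lk$. By the theorem of Miyanishi--Sugie and Fujita, a smooth affine surface has $\lk=-\infty$ if and only if it is \emph{affine-ruled}, i.e.\ contains a cylinder; see \cite{Mi2}.

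In \S\ref{s:monodr} we show that one acyclic fibre forces the monodromy group to be cyclic, with a generator $T$ such that $\det(1-T)=\pm1$ (Proposition \ref{p:acyclic}).

In \S\ref{s:additive} we compute the monodromy of a polynomial which is invariant under the additive group $\Ga$. Comparing the two computations gives the main result (Theorem \ref{t:main}). As a consequence, a plane stable under a connected algebraic group is rectifiable (Corollary \ref{c:group}).

Cylinders in the general fibres need not come from a cylinder in the total space, as shown by Dubouloz and Kishimoto \cite{DK}. In \S\ref{s:ruled} we prove that, for a polynomial with irreducible fibres, this can fail only when $F$ is the Milnor fibre of a simple singularity (Theorem \ref{t:ruled}).

In \S\ref{s:appl} we deduce that Dimca's criterion holds in three variables when $F$ is affine-ruled, a hypothesis which cannot be removed (Theorem \ref{t:dimca}). We then draw the consequences for a possible non-rectifiable plane.

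\section{The monodromy of a polynomial with an acyclic fibre}\label{s:monodr}

Two known ideas are combined in this section. One is the positivity of the Euler characteristic of perverse sheaves on a torus \cite{GL}. The other is the classical identity $\Delta(1)=\pm1$ for the Alexander polynomial of a knot. We refer to \cite{Di2} for perverse sheaves.

\begin{proposition}\label{p:acyclic}
Let $H\subset\bC^3$ be a smooth $\bZ$-acyclic surface with reduced equation $f=0$. Then:
\begin{enumerate}
\item[(a)] all fibres of $f$ are irreducible;
\item[(b)] for $i=1,2$, the group $\Mon^if$ is generated by the monodromy $T$ around $0$, and $\det(1-T)=\pm1$ on $H^i(F,\bQ)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $U=\bC^3\m H$ and let $k$ be $\bQ$ or $\bF_\ell$, with $\ell$ prime. By the Gysin sequence, $U$ has the homology of a circle, generated by a meridian of $H$. Hence $f:U\to\bC^*$ induces an isomorphism in cohomology.

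Let $\mathcal K$ be the cone of the trace map $Rf_!k_U\to k_{\bC^*}[-4]$. Up to a shift, this map is the Verdier dual of $k_{\bC^*}\to Rf_*k_U$. Therefore $H^*_c(\bC^*,\mathcal K)=0$.

A perverse sheaf $P$ on $\bC^*$ satisfies $H^j_c(\bC^*,P)=0$ for $j\neq0,1$. The perverse spectral sequence of $\mathcal K$ thus degenerates, and every perverse cohomology sheaf $P$ of $\mathcal K$ has $H^*_c(\bC^*,P)=0$. Since $\chi(\bC^*)=0$, we have
\[
0=\chi_c(\bC^*,P)=\sum_{t\in\bC^*}\dim\phi_t(P),
\]
where $\phi_t(P)$ is the space of vanishing cycles at $t$. So $P$ is a shifted local system. Its cohomology vanishes, which means that $1-T$ is invertible on it. We conclude that the cohomology sheaves of $\mathcal K$ are local systems on $\bC^*$ on which $1-T$ is invertible.

\smallskip
\noindent (a). The cokernel of $R^4f_!k\to k$ is a local system which vanishes at a general point, hence is zero. The kernel is a local system too, and so is $R^4f_!k$. All the fibres $F_t$, $t\ne0$, therefore have the same number $c$ of irreducible components. Suppose that a prime $\ell$ divides $c$, and take $k=\bF_\ell$. The sum of the canonical generators of $H^4_c(F,k)$ is then a nonzero invariant element in the kernel of the trace. This is a contradiction, so $c=1$.

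\smallskip
\noindent (b). For $i=1,2$ the sheaf $R^{4-i}f_!k$ is a cohomology sheaf of $\mathcal K$, and its general stalk is $H_c^{4-i}(F,k)\simeq H_i(F,k)$. Taking $k=\bQ$ shows that $T$ generates the monodromy group. Next, $(H_i(F,\bZ)/{\rm torsion})\otimes\bF_\ell$ is a subquotient of $H_i(F,\bF_\ell)$. Thus no prime $\ell$ divides the integer $\det(1-T)$.
\end{proof}

\section{Surfaces stable under a group action}\label{s:additive}

Nontrivial $\Ga$-actions on $\bC^3$ correspond to nonzero locally nilpotent derivations $\partial$ of $A$. We shall use the following facts about such a derivation; see also \cite{Fr}.
\begin{enumerate}
\item[(i)] $\ker\partial=\bC[a,b]$ is a polynomial ring in two variables \cite{Mi1}. It is factorially closed, so its irreducible elements remain irreducible in $A$.
\item[(ii)] There are $0\ne h\in\bC[a,b]$ and $s\in A$ such that $A_h=\bC[a,b]_h[s]$.
\item[(iii)] The quotient map $\pi=(a,b):\bC^3\to\bC^2$ is surjective \cite{Bo}.
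\end{enumerate}

The surfaces lying over $\{h=0\}$ were analysed by Kaliman in his work on free actions \cite{Ka3}. We need their contribution to the monodromy of the polynomial $f=a$.

Let $p_1,\dots,p_r$ be the irreducible factors of $h$ which do not belong to $\bC[a]$, and let $S_j=\{p_j(a,b)=0\}\subset\bC^3$. Fix a general value $t$. Denote by $B_j\subset\bC$ the set of roots of $p_j(t,\cdot)$, and by $Z_j$ the set of irreducible components of $S_j\cap F_t$.

By (i), the surface $S_j$ is reduced and irreducible. The function $a$ is not constant on it, since $a-c$ is irreducible in $A$ for every $c\in\bC$. Hence $S_j$ dominates the curve $\{p_j=0\}$, and $b$ induces a surjection $Z_j\to B_j$. The monodromy acts transitively on $Z_j$, because $S_j$ is irreducible. All the fibres of $Z_j\to B_j$ therefore have the same cardinality $d_j$.

\begin{lemma}\label{l:perm}
For $f=a$, there is an isomorphism of monodromy representations
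\begin{equation}\label{eq:perm}
H^2(F,\bQ)\simeq\bigoplus_{j=1}^r\bQ^{Z_j}/\bQ^{B_j},
\end{equation}
where $\bQ^{B_j}$ is embedded by pull-back. If all $d_j$ are equal to $1$, then $f$ is a coordinate.
\end{lemma}

\begin{proof}
For general $t$ the sets $B_j$ are pairwise disjoint; let $B$ be their union. By (ii), the map $b:F_t\to\bC$ restricts to a product $F^0\simeq(\bC\m B)\times\bC$ over $\bC\m B$. As $F_t$ is smooth and affine, the support of every fibre of $b$ is a disjoint union of affine lines \cite[Chapter 3, \S1]{Mi2}.

The fibres over $B_j$ are reduced. Indeed, together they form the scheme $S_j\cap F_t$, which is a general fibre of a function on the reduced surface $S_j$.

Consider the Gysin sequence
\[
H^1(F^0,\bQ)\to\bigoplus_j\bQ^{Z_j}\to H^2(F_t,\bQ)\to H^2(F^0,\bQ)=0.
\]
Residues identify its first term with $\bigoplus_j\bQ^{B_j}$. Since all multiplicities are $1$, the first map is the pull-back. This proves \eqref{eq:perm}.

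If all $d_j=1$, then every fibre of $b$ is a single reduced line. Thus $F_t$ is an affine line bundle over $\bC$, hence $F_t\simeq\bC^2$, and \eqref{eq:kaliman} applies.
\end{proof}

\begin{theorem}\label{t:main}
Let $H\subset\bC^3$ be a smooth $\bZ$-acyclic surface, for instance a plane, with reduced equation $f=0$. The following are equivalent:
\begin{enumerate}
\item[(a)] $f$ is a coordinate;
\item[(b)] $\bC^3\m H$ contains a cylinder;
\item[(c)] $H$ is stable under a nontrivial $\Ga$-action on $\bC^3$.
\end{enumerate}
\end{theorem}

\begin{proof}
Clearly (a) implies (b).

\smallskip
\noindent (b)$\Rightarrow$(c). We may assume that the base $Z$ of the cylinder is affine. The cylinder is then an affine open subset of $\bC^3$, hence of the form $\{g\ne0\}$, and $f$ divides $g$. The derivation $\partial/\partial s$ of $A_g=\mathcal O(Z)[s]$ annihilates all units, in particular $f$ and $g$. For large $N$, the derivation $g^N\partial/\partial s$ preserves $A$, is locally nilpotent and annihilates $f$.

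\smallskip
\noindent (c)$\Rightarrow$(a). Since $\Ga$ has no nontrivial characters, $f$ is invariant. Write $f=\varphi(a,b)$ and $\Gamma=\{\varphi=0\}$. By (iii), $\pi$ maps $H$ onto $\Gamma$. As $df=\pi^*d\varphi$ does not vanish on $H$, the curve $\Gamma$ is reduced and smooth. It is connected, and $H^1(\Gamma,\bQ)$ injects into $H^1(H,\bQ)=0$, so $\Gamma\simeq\bC$. By \cite{AM,Su}, $\varphi$ is a coordinate of $\bC[a,b]$. We may therefore assume that $f=a$, and Lemma \ref{l:perm} applies.

Suppose that $d_j\ge2$ for some $j$. We claim that a monodromy transformation $\gamma$ which acts trivially on $\bQ^{Z_j}/\bQ^{B_j}$ acts trivially on $Z_j$. Let $e_\zeta$ be the characteristic function of $\zeta\in Z_j$. Then $e_\zeta-e_{\gamma\zeta}$ is constant on the fibres of $Z_j\to B_j$. If $\gamma\zeta\neq\zeta$, this function takes the value $1$ at a single point, which contradicts $d_j\ge2$. The claim follows.

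By Proposition \ref{p:acyclic}(b) and the claim, the permutation group induced by the monodromy on $Z_j$ is generated by $T$. This group is transitive, so $T$ is a single cycle of length $n_jd_j$, where $n_j=|B_j|$. The characteristic polynomial of $T$ on $\bQ^{Z_j}/\bQ^{B_j}$ is therefore
\[
\frac{\lambda^{n_jd_j}-1}{\lambda^{n_j}-1},
\]
and its value at $\lambda=1$ is $d_j$. The summands of \eqref{eq:perm} with $d_j=1$ are zero. Altogether,
\[
\det\bigl(1-T\mid H^2(F,\bQ)\bigr)=d_1\cdots d_r.
\]
By Proposition \ref{p:acyclic}(b) this product is $1$. So all $d_j=1$, and $f$ is a coordinate by Lemma \ref{l:perm}.
\end{proof}

\begin{remark}
The action in Theorem \ref{t:main} is arbitrary: it may have fixed points, and its ring of invariants is not assumed to contain a coordinate. The analogous statement fails in ambient dimension $\ge5$, as one sees by multiplying the hypersurface of \cite{OA} by an affine space.
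\end{remark}

For the multiplicative group the corresponding statement follows from known results. We include the argument in order to cover all connected groups.

\begin{corollary}\label{c:group}
A plane $H\subset\bC^3$ which is stable under a nontrivial action of a connected algebraic group on $\bC^3$ is rectifiable.
\end{corollary}

\begin{proof}
The effective quotient of the group is linear, so it contains $\Ga$ or $\Gm$. By Theorem \ref{t:main} we need only treat $\Gm$, and by \cite{KKMR} we may assume that the action is diagonal.

Since $\chi(H)=1$, there is a fixed point on $H$, which we take as the origin. The equation $f$ is weighted homogeneous and has a nonzero linear part, which we may assume to be $x$. After inverting the action if necessary, at most one variable has negative weight.

\smallskip
\noindent\textit{Case 1: no weight is negative.} If $x$ has weight $0$, then $f$ does not involve the variables of positive weight, and Theorem \ref{t:main} applies. Otherwise $f=\alpha x+\beta$, where $\alpha,\beta\in\bC[y,z]$ and $\alpha\neq0$ has weight $0$.

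If both $y$ and $z$ have weight $0$, then $\beta=0$, and $f=x$ by irreducibility. If $y$, say, has positive weight, then $\alpha\in\bC[z]$. The triangular derivation $\alpha\,\partial_y-\beta_y\,\partial_x$ annihilates $f$, and Theorem \ref{t:main} applies again.

\smallskip
\noindent\textit{Case 2: one weight is negative.} If it is the weight of $x$, then $x$ divides $f$, so $f=x$. Suppose that it is the weight of $z$. Then $H\cap\{z=0\}$ is the set of points of $H$ whose orbit has a limit at $0\in\bC\supset\Gm$.

The action on $H\simeq\bC^2$ is linearisable \cite{Gu}, with the weights of the local coordinates $y,z$. Hence this set is an affine line, and $z$ vanishes simply along it. By \cite{AM,Su}, $f(x,y,0)$ is a coordinate of $\bC[x,y]$. The equation of a plane with this property is a coordinate, by \cite{EEM}.
\end{proof}

\section{Polynomials with affine-ruled general fibre}\label{s:ruled}

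We now ask when cylinders in the general fibres of $f$ produce a $\Ga$-action on $\bC^3$. Dubouloz and Kishimoto \cite{DK} proved that a family of affine-ruled surfaces contains a relative cylinder after a finite base change. Following them, we work with the generic fibre over its non-closed ground field. In our situation this fibre is factorial, which makes the obstruction explicit.

\begin{theorem}\label{t:ruled}
Let $f:\bC^3\to\bC$ be a polynomial whose fibres are all irreducible, and assume that $\lk(F)=-\infty$. Then at least one of the following holds:
\begin{enumerate}
\item[(a)] $f$ is invariant under a nontrivial $\Ga$-action on $\bC^3$;
\item[(b)] $F$ is isomorphic to a surface
\[
G(u,v,w)+(\text{terms of lower weight})=0,
\]
where $G$ is a weighted homogeneous equation of a singularity of type $A_n$, $D_n$ or $E_n$.
\end{enumerate}
In case {\rm(b)}, $F$ is diffeomorphic to the Milnor fibre of $G$, and $\Mon^2f$ has no nonzero invariant vector.
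\end{theorem}

Let $K=\bC(f)$, $A_K=A\otimes_{\bC[f]}K$ and $F_K=\Spec A_K$. This is a smooth and geometrically integral surface over $K$.

Every polynomial $f-c$ is irreducible. Indeed, it is a power of an irreducible polynomial, and a proper power would make the other fibres reducible. Hence $A_K$ is factorial and its group of units is $K^*$. The proof of the theorem rests on this observation and on the next two lemmas.

\begin{lemma}\label{l:descent}
Suppose that $g\in A_K\m K$ has general geometric fibres which are disjoint unions of affine lines. Then {\rm(a)} holds.
\end{lemma}

\begin{proof}
Let $L$ be the algebraic closure of $K(g)$ in the fraction field of $A$. The normal ring $A_K\otimes_{K[g]}K(g)$ contains $L$, and defines a form of the affine line over $L$. In characteristic zero such forms are trivial, so this ring is $L[s]$. Multiplying $\partial/\partial s$ by a suitable nonzero element of $\bC[f,g]$, we obtain a locally nilpotent derivation of $A$ which annihilates $f$.
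\end{proof}

For the singularities of pairs we use the terminology of \cite{KM}.

\begin{lemma}\label{l:cone}
Let $(Y,\Delta)$ be a projective plt surface pair over an algebraically closed field of characteristic zero, where $\Delta$ is an ample prime divisor. Assume that $Y\m\Delta$ is smooth and that $K_Y+\Delta\sim-e\Delta$ for some integer $e\ge1$. Then $Y\m\Delta$ is either the affine plane or a surface as in Theorem {\rm\ref{t:ruled}(b)}.
\end{lemma}

\begin{proof}
Let $R=\bigoplus_{k\ge0}H^0(Y,\mathcal O(k\Delta))$ and $C=\Spec R$, and let $s\in R_1$ be the canonical section. Then $\mathcal O(Y\m\Delta)=R/(s-1)$. Put $C_0=\Spec R/(s)$.

The cone $C$ is obtained from
\[
p:\tilde C=\Spec_Y\bigoplus_{k\ge0}\mathcal O(k\Delta)\to Y
\]
by contracting the zero section $E$. Let $\Delta'=p^{-1}(\Delta)$. The divisor of $s$ on $\tilde C$ is $E+\Delta'$.

Near a point of $\Delta$, the pair $(Y,\Delta)$ is the quotient of a smooth pair by a cyclic group acting freely in codimension one. The pair $(\tilde C,E+\Delta')$ is locally the corresponding quotient of a normal crossing pair. In particular $(\tilde C,\Delta')$ is plt, and
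\[
K_{\tilde C}+E+\Delta'\sim p^*(K_Y+\Delta)\sim-e\Delta'\sim eE.
\]
It follows that $K_C+C_0\sim0$, with crepant pull-back $K_{\tilde C}+\Delta'+(1-e)E$. Since $1-e\le0$, the pair $(C,C_0)$ is plt.

The divisor $C_0$ is principal. So $C$ is klt, hence Cohen--Macaulay, and has trivial canonical class. By adjunction \cite[Theorem 5.50 and Proposition 5.51]{KM}, $C_0$ is a normal Gorenstein klt surface. Its vertex is therefore a smooth point or a rational double point.

In the first case $R/(s)$ is a polynomial ring in two homogeneous variables. Then $R$ is a polynomial ring in $s$ and their lifts, and $Y\m\Delta$ is the plane.

In the second case $R/(s)$ has three homogeneous generators and one relation $G$, of type $A_n$, $D_n$ or $E_n$. Then $R$ is generated by $s$ and their lifts $u,v,w$, with one homogeneous relation which is congruent to $G$ modulo $s$. Setting $s=1$ gives the required equation.
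\end{proof}

\subsection*{Proof of Theorem \ref{t:ruled}}
Choose a smooth projective completion $V$ of $F_K$ over $K$ whose boundary $D$ has normal crossings and smooth $K$-irreducible components. Since $A_K$ is factorial with units $K^*$, the boundary components of any normal completion of $F_K$ form a basis of its divisor class group.

We run the $(K_V+D)$-minimal model program over $K$; see \cite{Ta}. All the pairs $(V_i,D_i)$ which occur are $\bQ$-factorial and dlt, and no positive multiple of $K_{V_i}+D_i$ is effective. By abundance for log surfaces, the program ends with a Mori fibre space. There are three possibilities.

\smallskip
\noindent\textit{Case 1: some step contracts a curve which is not in the boundary.} Consider the first such step $V_i\to V_{i+1}$. The contracted curve meets $F_K$ in a principal divisor $\{g=0\}$. It also meets $D_i$, because $F_K$ is affine. Hence
\[
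F':=V_{i+1}\m D_{i+1}=F_K\m\{g=0\}.
\]
As $(V_{i+1},D_{i+1})$ is log canonical, we get $\lk(F')=-\infty$. Thus $F'$ contains a cylinder over $\bar K$.

The unit $g$ is constant on the lines of this cylinder. These lines are closed in $F_{\bar K}$, so they are the components of the general fibres of $g$. Lemma \ref{l:descent} gives (a).

\smallskip
In the remaining cases the final pair $(Y,\Delta)$ satisfies $Y\m\Delta=F_K$.

\smallskip
\noindent\textit{Case 2: $Y$ is a Mori fibre space over a curve $B$.} The Picard number of $Y$ over $K$ is $2$, so $\Delta$ has two components. A general fibre is a smooth rational curve on which $K_Y+\Delta$ is negative. It must meet $\Delta$, and therefore meets it exactly once.

One component of $\Delta$ is thus vertical. Since the relative Picard number is $1$, this component is the support of the whole fibre over a closed point $q\in B$. A nonconstant function on $B\m\{q\}$ pulls back to an element $g\in A_K$ as in Lemma \ref{l:descent}, and (a) holds.

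\smallskip
\noindent\textit{Case 3: $Y$ has Picard number $1$ over $K$, and $-(K_Y+\Delta)$ is ample.} Now $\Delta$ is irreducible over $K$ and generates the class group. So $\Delta$ is ample and $K_Y+\Delta\sim-e\Delta$ for an integer $e\ge1$.

A dlt pair with irreducible boundary is plt, and its boundary is normal. Hence $\Delta_{\bar K}$ is smooth. It is connected, being ample, and therefore irreducible. Lemma \ref{l:cone} applies to $(Y_{\bar K},\Delta_{\bar K})$.

The resulting isomorphism is defined over a finite extension of $K$, so it specialises to the general fibre $F$. If $F\simeq\bC^2$, then (a) holds by \eqref{eq:kaliman}. Otherwise (b) holds.

\smallskip
It remains to prove the last assertion. Weighted rescaling turns the equation in (b) into a small deformation of $G$. So the smooth surface $F$ is diffeomorphic to the Milnor fibre of $G$; compare \cite{Br}. In particular $H_2(F,\bZ)$ is the negative definite root lattice of the corresponding type, and $H^2_c(F,\bQ)\to H^2(F,\bQ)$ is an isomorphism.

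Every class in $H^2(F,\bQ)$ thus extends to a smooth completion of $F$. This completion is a ruled surface, so $H^2(F,\bQ)$ is spanned by classes of divisors. Averaging over a finite Galois extension of $K$ shows that an invariant class is represented by a $\bQ$-divisor on $F_K$. Since $A_K$ is factorial, the class is zero. \qed

\section{Trivial monodromy and the remaining planes}\label{s:appl}

Let us first see what one can expect of Dimca's criterion in three variables.

\begin{remark}\label{r:tdp}
\emph{Trivial monodromy and irreducible fibres do not suffice.} The general fibre of
\[
f=\frac{(xz+1)^3-(yz+1)^2}{z}
\]
is a contractible surface with $\lk=1$, found by tom Dieck and Petrie \cite{tDP}. The monodromy is therefore trivial. Each fibre is irreducible over $\{z\neq0\}$ and meets $\{z=0\}$ in a line, hence is irreducible. But $f$ is not a coordinate, since $F_0$ is singular along $\{xz=yz=-1\}$.
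\end{remark}

\begin{remark}
\emph{Trivial monodromy and an affine-ruled general fibre do not suffice either.} For $f=x+x^2y$ we have $F\simeq\bC^*\times\bC$. The group $H^1(F,\bC)$ is generated by the invariant class $dx/x$, but $F_0$ is reducible.
\end{remark}

\begin{theorem}\label{t:dimca}
A polynomial $f:\bC^3\to\bC$ is a coordinate if and only if all its fibres are irreducible, $\Mon^1f$ and $\Mon^2f$ are trivial, and $\lk(F)=-\infty$.
\end{theorem}

\begin{proof}
The conditions are clearly necessary. Assume that they hold. In case (b) of Theorem \ref{t:ruled}, the space $H^2(F,\bQ)$ is nonzero and has no invariant vector other than $0$. So we are in case (a), and $f=\varphi(a,b)$ in the notation of \S\ref{s:additive}.

Since every $f-c$ is irreducible, so is every $\varphi-c$. For general $t$, the map $F_t\to\varphi^{-1}(t)$ is surjective. It induces an injection on $H^1(-,\bQ)$ which is compatible with the monodromy. Hence $\varphi$ has trivial monodromy, and it is a coordinate of $\bC[a,b]$ by \cite{Di}.

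We may now assume that $f=a$. The monodromy acts transitively on $Z_j$ and on $B_j$, so $\bQ^{Z_j}/\bQ^{B_j}$ has no nonzero invariant vector. As $\Mon^2f$ is trivial, \eqref{eq:perm} forces $d_j=1$ for all $j$. Lemma \ref{l:perm} completes the proof.
\end{proof}

We finally return to the Abhyankar--Sathaye conjecture.

\begin{theorem}\label{t:alternative}
Suppose that $H\subset\bC^3$ is a non-rectifiable plane, with reduced equation $f=0$ and complement $U$. Then one of the following holds:
\begin{enumerate}
\item[(a)] $F$ is a surface as in Theorem {\rm\ref{t:ruled}(b)}, of type $A_{2k}$, $D_4$, $E_6$ or $E_8$;
\item[(b)] $\lk(F)\ge0$, $\lk(U)\ge0$, and $U$ admits no nontrivial action of a connected algebraic group.
\end{enumerate}
\end{theorem}

\begin{proof}
\textit{Case $\lk(F)=-\infty$.} By Proposition \ref{p:acyclic}(a), Theorem \ref{t:ruled} applies. Its first alternative is excluded by Theorem \ref{t:main}. Thus $T$ is an isometry of an irreducible root lattice, with $\det(1-T)=\pm1$.

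Neither $\lambda-1$ nor $\lambda+1$ can divide the characteristic polynomial of $T$. Since $T$ has finite order, the rank of the lattice is even. For $n\ge5$, every isometry of $D_n$ is a signed permutation of the coordinates. Each of its cycles contributes a factor $0$ or $2$ to $\det(1-T)$, so these types are excluded. This leaves the list in (a).

\smallskip
\noindent\textit{Case $\lk(F)\ge0$.} The logarithmic Kodaira dimension is subadditive for fibrations in surfaces \cite{Ha}. Applied to $f:U\to\bC^*$, this gives $\lk(U)\ge0$. In particular $U$ contains no cylinder and has no nontrivial $\Ga$-action.

Suppose that $\Gm$ acts nontrivially on $U$, with generating vector field $\xi$. The units on $U$ are the constant multiples of the powers of $f$, so $\xi(f)=Nf$ for some $N\in\bZ$. If $\xi$ is regular on $\bC^3$, then $A$ is a graded subring of $\mathcal O(U)$. The action then extends to $\bC^3$, contrary to Corollary \ref{c:group}. Hence $\xi=f^{-p}\zeta$, where $p\ge1$ and $\zeta$ is a polynomial vector field not divisible by $f$.

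Let $\Omega=dx\wedge dy\wedge dz$, and let $\eta=gf^{-k}\Omega^{\otimes m}$ be a nonzero logarithmic pluricanonical form on $U$, with $g\in A$ prime to $f$. We have $k\ge1$, since otherwise $\eta$ would be a logarithmic form on $\bC^3$.

The field $\xi$ is tangent to the boundary of an equivariant normal crossing completion of $U$. Therefore
\[
gf^{-k}(\iota_\xi\Omega)^{\otimes m}
\]
is a logarithmic tensor. This property does not depend on the completion, so we may test it along $H$.

Since $\zeta(f)=Nf^{p+1}$, the field $\zeta$ is tangent to $H$ and generically nonzero on it. At a general point of $H$, the form $\iota_\zeta\Omega$ is thus $f$ times a nonvanishing section of $\Omega^2(\log H)$. Our tensor has order $-k+m(1-p)$ along $H$, as a section of $\Omega^2(\log H)^{\otimes m}$. This order is negative, which is a contradiction.

As $U$ admits no nontrivial action of $\Ga$ or $\Gm$, assertion (b) follows.
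\end{proof}

\begin{remark}
Alternative (a) cannot be excluded using only the topology of the ambient space. The Russell cubic $\{x+x^2y+z^2+w^3=0\}$ is diffeomorphic to $\bC^3$, although it is not isomorphic to it \cite{ML}. The zero fibre of the function $y$ on this threefold is a plane, while its other fibres are surfaces of type $A_2$.
\end{remark}

\begin{question}
Can alternative (a) occur on $\bC^3$? If it cannot, then a plane $H$ is rectifiable if and only if $\lk(\bC^3\m H)=-\infty$.
\end{question}

\end{document}
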